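\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem*{Conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\renewcommand\ge{\geqslant}
\renewcommand\le{\leqslant}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\f{\varphi}
\def\e{\varepsilon}
\def\l{\lambda}
\def\G{\Gamma}

\begin{document}

\title[Typical analytic curves are good]
{Complex geometric control and lower bounds for eigenfunctions on
typical analytic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a typical analytic curve on a compact analytic surface
is good in the sense of Toth and Zelditch for all Laplace
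eigenfunctions at once, whatever the multiplicities. Goodness holds
almost surely for random analytic perturbations of a two-sided closed
curve. In any dimension it also follows from a stable geometric
condition: the complexified hypersurface meets every complexified
geodesic at a non-real point. On the round sphere this condition holds
for an open dense set of analytic curves.
\end{abstract}

\maketitle

\section{Introduction}

Given an analytic curve $\G$ on a compact analytic Riemannian surface
and a Laplace eigenfunction $\f$ of large frequency $\l$, how small
can $\f$ be on $\G$? It may vanish identically, as infinitely many
spherical harmonics do on the equator. One expects this to be
exceptional, and the restriction of $\f$ to a typical curve to be at
least $e^{-C\l}$ times its maximum on the surface. Toth and Zelditch
\cite{TZ09,TZ21} called curves with this property \emph{good}, and
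showed that they meet the nodal lines in $O(\l)$ points. The problem
is to decide whether goodness is indeed typical.

The available results either use the special structure of flat or
hyperbolic surfaces, or discard a sparse set of eigenfunctions. The
round sphere is the hardest test. Its eigenspaces have the largest
possible dimension, and a harmonic of degree $m$ can be made to vanish
at any $2m$ points of the curve. Bourgain and Rudnick \cite{BR11}
raised the question of which curves on the sphere lie on infinitely
many nodal sets; even for parallels it leads to delicate arithmetic
\cite{MW}.

The problem of typicality is solved below in the sense of measure on
every compact analytic surface, and in the sense of category on the
round sphere. No eigenfunction of large frequency is discarded. We do
not obtain a classification of all curves that fail to be good.

The main step, carried out in \S\ref{sec:control}, is an
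observability inequality in the complex domain, valid in every
dimension. An eigenfunction continued to a Grauert tube concentrates
along some complexified geodesic, and it cannot be small on a complex
hypersurface that crosses this geodesic at a non-real point. In
\S\ref{sec:typical} we deduce the statement about category and prove
the one about measure by an independent counting argument. The last
section discusses the limits of the method and states a conjecture.

\section{Restrictions of eigenfunctions revisited}

\subsection{Good hypersurfaces}
Throughout, $(M,g)$ is a compact connected real analytic Riemannian
manifold of dimension $n\ge2$, without boundary. An
\emph{eigenfunction of frequency $\l$} is a nonzero solution of
$\Delta\f+\l^2\f=0$. We assume $\l\ge1$ and write
$\|\f\|=\max_M|\f|$. The letters $C,c$ denote positive constants
independent of $\f$ and $\l$. We put $\T=\R/2\pi\mathbb Z$.

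\begin{Def}
A piece of analytic hypersurface $\G\subset M$ is \emph{good} if there
are $C$ and $\l_0$ such that
\begin{equation}\label{good}
  \sup_\G|\f|\ge e^{-C\l}\,\|\f\|
\end{equation}
for every eigenfunction of frequency $\l\ge\l_0$.
\end{Def}

For compact $\G$ the $L^2$-norms give the same notion, since the
gradient of $\f$ is bounded by a power of $\l$ times $\|\f\|$. The
link with zeros is the following standard consequence of Jensen's
formula and the Riesz representation of $\log|F|$.

\begin{Lem}\label{lem:jensen}
Let $E$ be the circle $\T$ or a real segment, and $W$ a connected
complex neighborhood of $E$. If $F$ is holomorphic in $W$, with
$|F|\le e^{L}$ in $W$ and $\max_E|F|\ge e^{-L}$ for some $L\ge1$, then
$F$ has at most $CL$ zeros on $E$, and
$\int_E\bigl|\log|F|\bigr|\le CL$. Here $C$ depends only on $E$ and
$W$.\qed
\end{Lem}

Together with the growth bound (T3) below, this shows that an
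eigenfunction of large frequency has $O(\l)$ zeros on a good closed
analytic curve \cite{TZ09,TZ21}.

\subsection{Known lower bounds}
The \emph{Cauchy data} on a hypersurface always satisfy an exponential
lower bound, by unique continuation. The difficulty in \eqref{good} is
that the normal derivative is not observed.

Bourgain and Rudnick \cite{BR12} proved a uniform lower bound for
curves with nonvanishing curvature on the standard flat two-torus,
using lattice points on circles. Jung \cite{Jung} proved goodness of
geodesic circles and closed horocycles on hyperbolic surfaces. El-Hajj
and Toth \cite{ET} treated convex curves in convex planar domains
along quantum ergodic sequences. On a general manifold, Toth and
Zelditch \cite{TZ21} obtained \eqref{good} along a subsequence of
density one, assuming real geometric control and an asymmetry
condition. Restrictions of quantum ergodic sequences to complex
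hypersurfaces of a Grauert tube were studied by Toth and Xiao
\cite{TX}.

The arguments below:
\begin{enumerate}
\item give a sufficient condition for \eqref{good} on any analytic
manifold, with no hypothesis on the geodesic flow;
\item show that on a surface every closed analytic curve is a limit of
curves satisfying this condition, and that on the round sphere such
curves form an open dense set;
\item show that on any surface almost every small analytic
perturbation of a two-sided closed curve is good.
\end{enumerate}

Several ingredients are borrowed. Holomorphic continuation of
eigenfunctions is used as in \cite{DF,TZ09}. The choice of a peak
point imitates the Wiman--Valiron method \cite{Hay}. The rescaling
about a geodesic is the parabolic equation method \cite{BB}; for its
counterpart in Grauert tubes see \cite{CR}. The control condition is
modelled on that of Bardos, Lebeau and Rauch \cite{BLR}.

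\section{Observation from complex hypersurfaces}\label{sec:control}

\subsection{Tubes, geodesics, coordinates}
Let $SM$ be the unit tangent bundle, and $\gamma_\xi$ the geodesic
with initial velocity $\xi\in SM$. Call $\e>0$ \emph{admissible} if
$M$ has a complexification $M_\e$ with the following properties.
\begin{itemize}
\item[(T1)] The metric extends to $M_\e$ as a holomorphic
nondegenerate bilinear form.
\item[(T2)] Each $\gamma_\xi$ extends holomorphically to the strip
$|\Im t|<\e$, and $(\xi,s)\mapsto\gamma_\xi(is)$ is a diffeomorphism
of $SM\times(0,\e)$ onto $M_\e\smallsetminus M$. The function $\tau$,
equal to $s$ at $\gamma_\xi(is)$ and to $0$ on $M$, is continuous, and
the sets $\{\tau\le s\}$, $s<\e$, are compact.
\item[(T3)] Each eigenfunction extends holomorphically to $M_\e$, and
$\max_{\tau\le s}|\f|\le e^{C_s\l}\|\f\|$ for $s<\e$.
\end{itemize}
All sufficiently small $\e$ are admissible: see \cite{GS,LS} for (T1),
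(T2), and \cite{DF} for (T3). For the round sphere $S^n$ one can take
$\e=\infty$ and $M_\e=\{z\in\C^{n+1}:z\cdot z=1\}$. In that case (T3)
holds because a harmonic of degree $m$ is a trigonometric polynomial
of degree at most $m$ on each great circle.

Fix an admissible $\e$. Note that $\tau(\gamma_\xi(t))=|\Im t|$. By
the maximum principle, $\max_{\tau=s}|\f|$ is nondecreasing in $s$ and
is at least $\|\f\|$.

Complete $\xi$ to an orthonormal frame and transport the frame along
$\gamma=\gamma_\xi$. The resulting normal fields $e_1,\dots,e_{n-1}$
extend holomorphically to the strip. The \emph{Fermi coordinates}
$(t,v)$ are given by
\[
  \Phi(t,v)=\exp_{\gamma(t)}\textstyle\sum_jv_je_j(t).
\]
For $t$ in a compact part of the strip and small $v\in\C^{n-1}$, the
map $\Phi$ is locally biholomorphic and depends continuously on the
frame. In these coordinates
$\Delta=g^{\alpha\beta}\partial_\alpha\partial_\beta+b^\alpha\partial_\alpha$,
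where
\begin{equation}\label{fermi}
\begin{gathered}
  g^{tt}=1+q(t,v)+O(|v|^3),\qquad g^{tj}=O(|v|^2),\\
  g^{jk}=\delta_{jk}+O(|v|^2),\qquad b^\alpha=O(|v|),
\end{gathered}
\end{equation}
and $q$ is a quadratic form in $v$, holomorphic in $t$. These
classical formulas extend from real to complex $t$ by analytic
continuation.

\begin{Lem}\label{lem:tau}
Locally uniformly in $0<\Im t<\e$ and in the frame,
\begin{equation}\label{tau}
  \tau(\Phi(t,v))=\Im t+O(|v|^2).
\end{equation}
Consequently, in any holomorphic coordinates on
$M_\e\smallsetminus M$,
\begin{equation}\label{eikonal}
  g^{\alpha\beta}\,\partial_\alpha\tau\,\partial_\beta\tau=-\tfrac14.
\end{equation}
\end{Lem}

\begin{proof}
After a real shift of $t$, we may work at $t=is$. The real Jacobi
fields $J$ normal to $\gamma$ form a space of dimension $2n-2$, and
they come from variations of $\xi$ in $SM$. Since
$\tau(\gamma_\xi(is))=s$ for all $\xi$, we have $d\tau(J(is))=0$.

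By analytic continuation, $J(is)$ lies in the complex hyperplane
$g$-orthogonal to $\dot\gamma(is)$. By (T2) the map $J\mapsto J(is)$
is injective, so its image is the whole hyperplane, whose real
dimension is also $2n-2$. Hence $d\tau$ vanishes in all the
$v$-directions, which gives \eqref{tau}. At $v=0$ we obtain
$\partial\tau=dt/2i$ and $g^{tt}=1$. This proves \eqref{eikonal},
since every non-real point lies on some complexified geodesic.
\end{proof}

\subsection{Peak points}
The natural weight for an eigenfunction in the tube is $e^{-\l\tau}$.
We need a point where the weighted function is maximal up to a
constant factor. A loss of a power of $\l$ would not be acceptable.

\begin{Lem}\label{lem:peak}
Let $0<a<b<\e$. There is a compact interval $I\subset(a,b)$ with the
following property. Every eigenfunction has a point $z_*$ with
$\tau(z_*)\in I$ such that, for every compact $I'\subset(a,b)$,
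\begin{equation}\label{peak}
  |\f(z)|\,e^{-\l\tau(z)}\le C_{I'}\,|\f(z_*)|\,e^{-\l\tau(z_*)}
  \qquad\text{when }\tau(z)\in I'.
\end{equation}
The constant $C_{I'}$ does not depend on $\f$ or $\l$.
\end{Lem}

\begin{proof}
Put $\omega(s)=-\kappa\log\bigl((s-a)(b-s)\bigr)$ and
$G(s)=\l s+\omega(s)$, with $\kappa>0$ to be chosen. The function
$\log|\f|-G(\tau)$ attains its maximum on the shell $a<\tau<b$ at some
point $z_*$. Below, the derivatives of $G$ and $\omega$ are evaluated
at $\tau(z_*)$. Since $\max_{\tau=s}|\f|$ is nondecreasing, $G'\ge0$.

Cover the closed shell by finitely many holomorphic charts, and let
$h$ be a branch of $\log\f$ near $z_*$. The first order condition for
a maximum is $\partial_\alpha h=2G'\partial_\alpha\tau$. The second
order condition gives
\[
  \Re\bigl(\partial_\alpha\partial_\beta h\;w^\alpha w^\beta\bigr)
  \le C(G'+\omega'')\,|w|^2,\qquad w\in\C^n.
\]
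Multiplying $w$ by unimodular numbers and polarizing, we obtain
$|\partial_\alpha\partial_\beta h|\le C(G'+\omega'')$. The eigenvalue
equation reads
\[
  g^{\alpha\beta}(\partial_\alpha h\,\partial_\beta h
  +\partial_\alpha\partial_\beta h)+b^\alpha\partial_\alpha h=-\l^2 .
\]
Together with \eqref{eikonal}, it yields
\[
  |G'^2-\l^2|\le C_1(G'+\omega''),
\]
where $C_1$ depends only on the shell.

Put $\Sigma=G'+\l\ge1$. Then $|G'^2-\l^2|=|\omega'|\Sigma$ and
$|\omega'|\le\Sigma$. An elementary computation gives
$\omega''\le2\omega'^2/\kappa+32\kappa/(b-a)^2$. Therefore
\[
  |\omega'|\Sigma\le C_1\Sigma+\frac{2C_1}{\kappa}\,|\omega'|\Sigma
  +\frac{32C_1\kappa}{(b-a)^2}.
\]
Choose $\kappa=4C_1$. Then $|\omega'|$ is bounded independently of
$\f$ and $\l$, so $\tau(z_*)$ lies in a fixed compact interval $I$.
Since $\omega$ is bounded on $I\cup I'$, the maximality of $z_*$ gives
\eqref{peak}.
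\end{proof}

\subsection{The control condition}
A \emph{complex extension} of $\G$ is a connected complex manifold $Y$
of dimension $n-1$ together with a holomorphic map
$\iota\colon Y\to M_\e$. We require that, in some holomorphic chart of
$Y$, a nonempty open piece of $\R^{n-1}$ be mapped into $\G$.

\begin{Def}
The map $\iota$ \emph{controls} the geodesic $\gamma$ at $(t_0,y_0)$
if $0<\Im t_0<\e$, $\iota(y_0)=\gamma(t_0)$, and $y_0$ is an isolated
zero of $v\circ\iota$. Here $(t,v)$ are the Fermi coordinates near
$(t_0,0)$. The extension is \emph{controlling} if it controls every
geodesic $\gamma_\xi$, $\xi\in SM$.
\end{Def}

The intersection is allowed to be tangential. What matters is that it
is isolated and not real.

\begin{Lem}\label{lem:stable}
Suppose that $\iota$ controls $\gamma$ at $(t_0,y_0)$. Let $\Phi_j$ be
the Fermi maps of geodesics $\gamma_j$ whose frames converge to that
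of $\gamma$. Let $\iota_j\to\iota$ uniformly near $y_0$, and let
$v_j\to0$. Then for large $j$ there are $t_j\to t_0$ and $y_j\to y_0$
with
\[
  \iota_j(y_j)=\Phi_j(t_j,v_j).
\]
If $v_j=0$, then $\iota_j$ controls $\gamma_j$ at $(t_j,y_j)$.
\end{Lem}

\begin{proof}
Let $V_j$ and $V$ be the $v$-components of the local inverses of
$\Phi_j$ and $\Phi$. Choose a small closed ball about $y_0$ in which
$y_0$ is the only zero of $V\circ\iota$. On this ball the maps
$V_j\circ\iota_j-v_j$ converge uniformly to $V\circ\iota$. By
Rouch\'e's theorem for holomorphic maps, they have zeros in the ball,
and these zeros tend to $y_0$. The zeros form a compact analytic
subset of the open ball, so they are isolated.
\end{proof}

\begin{Thm}\label{thm:control}
If $\G$ has a controlling complex extension $(Y,\iota)$, then $\G$ is
good. Moreover, there are a compact set $K\subset Y$ and numbers
$s_0\in(0,\e)$, $c>0$, $\l_0$ such that
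\begin{equation}\label{observe}
  \max_{\iota(K)}\,|\f|\,e^{-\l\tau}\ \ge\
  c\,\max_{\tau=s_0}\,|\f|\,e^{-\l\tau}
\end{equation}
for every eigenfunction of frequency $\l\ge\l_0$.
\end{Thm}

\subsection{Rescaling: beginning of the proof of
Theorem~\ref{thm:control}}
By Lemma~\ref{lem:stable} and compactness of $SM$, there are a compact
set $K\subset Y$ and numbers $0<a<b<\e$ such that every geodesic is
controlled at a pair $(t_0,y_0)$ with $a<\Im t_0<b$ and $y_0$ interior
to $K$. Put $s_0=(a+b)/2$.

Suppose that \eqref{observe} fails for every choice of $c$ and $\l_0$.
Then there are eigenfunctions $\f_j$ with $\l_j\to\infty$ for which
the ratio of the two maxima tends to zero. Let $z_j=\gamma_j(is_j)$ be
their peak points, and normalize so that
$|\f_j(z_j)|e^{-\l_js_j}=1$. By \eqref{peak} the maxima on the level
$\tau=s_0$ are bounded. Hence
\begin{equation}\label{small}
  \max_{\iota(K)}|\f_j|\,e^{-\l_j\tau}\longrightarrow0.
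\end{equation}
After passing to a subsequence, $s_j\to s_*\in(a,b)$, and the
geodesics $\gamma_j$ converge, with chosen frames, to a geodesic
$\gamma$.

Let $\Pi$ be the strip $a<\Im t<b$, and define
\[
  u_j(t,w)=e^{i\l_jt}\,\f_j\bigl(\Phi_j(t,\l_j^{-1/2}w)\bigr).
\]
On any compact subset of $\Pi\times\C^{n-1}$ these functions are
holomorphic for large $j$. By \eqref{tau},
\begin{equation}\label{compare}
  |u_j(t,w)|=e^{O(|w|^2)}\cdot
  \bigl(|\f_j|e^{-\l_j\tau}\bigr)\bigl(\Phi_j(t,\l_j^{-1/2}w)\bigr).
\end{equation}
By \eqref{peak} the $u_j$ are therefore locally bounded. A subsequence
converges, with all derivatives, to a holomorphic function $u$ on
$\Pi\times\C^{n-1}$, and $|u(is_*,0)|=1$.

Substitute $\f_j=e^{-i\l_jt}u_j$ into the eigenvalue equation. By
\eqref{fermi} the terms of order $\l_j^2$ cancel. After division by
$\l_j$ we are left with
\[
  -2i\,\partial_tu_j+\Delta_wu_j-q_j(t,w)\,u_j=O(\l_j^{-1/2})
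\]
locally uniformly, where $\Delta_w=\sum\partial_{w_k}^2$. In the
limit,
\begin{equation}\label{schr}
  2i\,\partial_tu=\Delta_wu-q(t,w)\,u .
\end{equation}

The geodesic $\gamma$ is controlled at some $(t_0,y_0)$ with
$t_0\in\Pi$ and $y_0$ interior to $K$. Fix $w\in\C^{n-1}$.
Lemma~\ref{lem:stable} provides $t_j\to t_0$ and $y_j\in K$ with
$\iota(y_j)=\Phi_j(t_j,\l_j^{-1/2}w)$. By \eqref{small} and
\eqref{compare}, $u_j(t_j,w)\to0$. Thus $u(t_0,w)=0$ for all $w$.

Differentiating \eqref{schr} repeatedly in $t$, we find that all the
derivatives $\partial_t^ku(t_0,\cdot)$ vanish identically. Hence
$u\equiv0$, which contradicts $|u(is_*,0)|=1$. This proves
\eqref{observe}.

\subsection{Return to the real domain: end of the proof of
Theorem~\ref{thm:control}}
Let $E\subset Y$ be a closed real cube in the chart from the
definition of an extension, so that $\iota(E)\subset\G$. There are a
compact set $K'\subset Y$ and $\theta\in(0,1)$ such that
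\[
  \max_K|F|\le\bigl(\max_E|F|\bigr)^{\theta}
  \bigl(\max_{K'}|F|\bigr)^{1-\theta}
\]
for all $F$ holomorphic on $Y$. Indeed, the two-constants theorem,
applied in one variable at a time, gives such a bound on a complex
ball about the center of $E$. The three-circles theorem then carries
it along finitely many chains of balls covering $K$. Here we use that
$Y$ is connected.

Take $F=\f\circ\iota$. By \eqref{observe},
$\max_K|F|\ge ce^{-\l s_0}\|\f\|$. By (T3),
$\max_{K'}|F|\le e^{C\l}\|\f\|$. The inequality \eqref{good}
follows.\qed

\subsection{Algebraic hypersurfaces on spheres}
On the sphere the control condition can be read off from the roots of
binary forms. A vector $z\in\C^{n+1}$ is called isotropic if
$z\cdot z=0$.

\begin{Cor}\label{cor:alg}
Let $\psi$ be a real form in $n+1$ variables that defines a
nonsingular complex projective hypersurface. Suppose that on every
real two-dimensional subspace, $\psi$ is not identically zero and has
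a complex root that is neither isotropic nor proportional to a real
vector. Then every nonempty open piece of $\{\psi=0\}\cap S^n$ is
good.
\end{Cor}

\begin{proof}
The manifold $\{\psi=0,\ z\cdot z=1\}$ is an unramified double cover
of the projective hypersurface with its isotropic points removed. This
base is connected. Let $Y$ be the component of the cover through a
point of the given real piece. It contains at least one point of each
pair $\pm z$.

Let $\gamma(t)=e\cos t+e'\sin t$ be a geodesic. By hypothesis
$\psi\circ\gamma$ has an isolated non-real zero $t_0$. Since $\psi$ is
real, we may assume $\Im t_0>0$. One of the points $\gamma(t_0)$ and
$\gamma(t_0+\pi)=-\gamma(t_0)$ lies on $Y$. Thus $Y$ is controlling.
\end{proof}

\begin{Rem}\label{rem:sextic}
The hypothesis on the roots is open in $\psi$, by compactness of the
Grassmannian. For $n=2$ and $c>0$ it is satisfied by
\[
  \psi_0=(x^2+y^2-cz^2)(2x^2+y^2+z^2)(x^2+2y^2+z^2).
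\]
Indeed, $x$ and $y$ cannot both vanish on a plane. So on each plane
one of the two definite factors is not proportional to $x^2+y^2+z^2$,
and its roots are neither real nor isotropic. Hence every nonsingular
real sextic close to $\psi_0$ defines good ovals, as close as we
please to the parallels $x^2+y^2=cz^2$.
\end{Rem}

\section{Typical curves on surfaces}\label{sec:typical}

From now on $n=2$. Denote by $S_\rho$ the annulus
$\{|\Im t|<\rho\}/2\pi\mathbb Z$. For $0<\rho\le\infty$, let
$\mathcal X_\rho$ be the space of holomorphic maps
$P\colon S_\rho\to\C^3$ that send $\T$ into $\R^3\smallsetminus\{0\}$,
with the topology of uniform convergence on compact sets. Each such
$P$ defines the closed curve $P/|P|$ on $S^2$.

\begin{Thm}\label{thm:category}
\textup{1.} On a compact analytic surface, every closed analytic curve
is a limit of closed analytic curves that have controlling extensions.
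The convergence is uniform in a fixed complex neighborhood of $\T$.

\textup{2.} For every $\rho$, the maps $P$ for which the curve $P/|P|$
on $S^2$ is good contain an open dense subset of $\mathcal X_\rho$.
\end{Thm}

To state the result about measure, let
$\sigma\colon\T\times(-1,1)\to M$ be an analytic local diffeomorphism,
for instance tubular coordinates along a two-sided closed analytic
curve. Put $\mathbf e_0=1$, and for $k\ge1$ put
$\mathbf e_k=\sqrt2\cos kt$ and $\mathbf e_{-k}=\sqrt2\sin kt$. For
$\rho,\delta>0$ consider the random curve
\begin{equation}\label{random}
  \G_f=\{\sigma(t,f(t)):t\in\T\},\qquad
  f=\delta\sum_{k\in\mathbb Z}\xi_k\,e^{-\rho|k|}\,\mathbf e_k,
\end{equation}
where the $\xi_k$ are independent and uniformly distributed on
$[-1,1]$.

\begin{Thm}\label{thm:measure}
For every $\rho>0$ and all sufficiently small $\delta>0$, the curve
$\G_f$ is good with probability one. More precisely, there is a
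constant $A$ such that, for every large $\l$, the probability that
some real eigenfunction of frequency $\l$ satisfies
$\max_{\G_f}|\f|\le e^{-A\l}\|\f\|$ is at most $e^{-\l^2}$.
\end{Thm}

In particular, on a curve that is typical in either sense, every
eigenfunction of large frequency has $O(\l)$ zeros.

\subsection{Prescribing discs: proof of Theorem~\ref{thm:category}}
Fix an admissible $\e'$ and a number $s_1\in(0,\e')$. For $\xi\in SM$
the small disc $v\mapsto\Phi(is_1,v)$ controls $\gamma_\xi$. By
Lemma~\ref{lem:stable} and compactness of $SM$, finitely many such
closed discs $d_1,\dots,d_k$ in $M_{\e'}$ have the following property:
any $k$ holomorphic discs sufficiently close to them jointly control
all geodesics.

To prove the first assertion, embed $M$ analytically in some $\R^N$
\cite{Gr}. The nearest point projection extends to a holomorphic map
$\pi\colon U\to M_\e$, where $U$ is a neighborhood of $M$ in $\C^N$.
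For small $\e'$ the embedding extends to $M_{\e'}$, takes values in
$U$, and is a right inverse of $\pi$. We identify $M_{\e'}$ with its
image.

The given curve extends to a holomorphic map of a neighborhood of some
closed annulus $\overline{S_\rho}$ into $M_{\e'}$. Place $k$ small
closed discs $D_1,\dots,D_k$ above this annulus, with disjoint
projections to $\T$, and join each to the annulus by a vertical
segment. Let $L$ be the resulting set together with its mirror image.
Define a continuous map $L\to M_{\e'}$, commuting with conjugation, as
follows. On $\overline{S_\rho}$ it is the given curve, on $D_j$ it is
$d_j$ in an affine parametrization, and on the segments it is any
connecting path.

The complement of $L$ in the cylinder has two components, one at each
end. By Mergelyan's theorem the map is uniformly approximated on $L$
by trigonometric polynomials $P$ with values in $\C^N$. Replacing
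$P(t)$ by $\frac12\bigl(P(t)+\overline{P(\bar t)}\bigr)$, we make them
real on $\T$. For a close approximation, $\pi\circ P$ is defined on a
connected neighborhood of $L$. There it is a controlling extension of
the curve $\pi\circ P|_\T$.

To prove the second assertion, let $Y_P$ be the component of
\[
  \{(t,r):t\in S_\rho,\ r^2=P(t)\cdot P(t)\ne0\}
\]
that contains the points $(t,|P(t)|)$, $t\in\T$, and put
$\iota=P(t)/r$. This is a complex extension of the curve. It covers
the connected set $\{P\cdot P\ne0\}$. The sign of $r$ is irrelevant
for control, since $\gamma(t+\pi)=-\gamma(t)$. By
Lemma~\ref{lem:stable} and compactness of $SM$, the set of $P$ for
which $Y_P$ is controlling is open.

To see that this set is dense, take $P_0\in\mathcal X_\rho$ and
$0<\rho'<\rho$. Place $k$ disjoint closed discs $D_j$ in the region
$\rho'<\Im t<\rho$. By Runge's theorem and the same symmetrization,
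there is a real trigonometric polynomial $P$ that is as close as we
wish to $P_0$ on $\overline{S_{\rho'}}$ and to $d_j$ on $D_j$. Then
$Y_P$ is controlling, and Theorem~\ref{thm:control} applies.\qed

\subsection{Transversality at many points: beginning of the proof of
Theorem~\ref{thm:measure}}
Choose $r\le\min(1,\rho/4)$ so small that $\sigma$ extends
holomorphically, with values in $M_\e$, to a neighborhood of
$\{|\Im t|\le2r,\ |y|\le2r\}$. Take $\delta$ so small that every
series $f$ in \eqref{random} satisfies $|f|\le r/2$ for
$|\Im t|\le2r$. All constants below are uniform in $f$.

Let $\f$ be a real eigenfunction with $\|\f\|=1$, and put
$u=\f\circ\sigma$. By (T3) and the Cauchy estimates,
\begin{equation}\label{upper}
  |u|+|u_y|\le e^{C\l}\qquad\text{for }|\Im t|\le2r,\ |y|\le3r/2.
\end{equation}
Put $\Psi(t)=(u^2+u_y^2)(t,f(t))$.

\begin{Lem}\label{lem:cauchy}
There are constants $B$ and $C_2$ such that, for every $N$, the
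inequality $\Psi<e^{-B\l}$ holds at no more than $N/4+C_2\l$ of the
points $t_j=2\pi j/N$, $j=1,\dots,N$.
\end{Lem}

\begin{proof}
We first show that $\max_\T\Psi\ge e^{-C\l}$. Let
$\beta^2=\max_\T\Psi$. By \eqref{upper} and the three-lines theorem,
the functions $u(t,f(t))$ and $u_y(t,f(t))$ are bounded by
$\beta^{1/2}e^{C\l}$ for $|\Im t|\le r$.

The function $u(t,y)e^{\l x}$ is harmonic for the product metric, with
one extra variable $x$. After the substitution $y\mapsto y+f(t)$, its
equation has uniformly bounded holomorphic coefficients, and the plane
$y=0$ is uniformly noncharacteristic near the real points. The
Cauchy--Kovalevskaya theorem with estimates
\cite[Theorem~9.4.5]{Ho1} bounds the solution, in a ball of fixed
radius, by a constant times the supremum of its holomorphic Cauchy
data. So $|\f|\le\beta^{1/2}e^{C\l}$ on a ball of fixed radius in $M$.
On every such ball $\max|\f|\ge e^{-C\l}$, by the theorem of Donnelly
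and Fefferman \cite{DF}. Hence $\beta\ge e^{-C\l}$.

Lemma~\ref{lem:jensen} now gives $\int_\T|\log\Psi|\le C\l$. For large
$B$, the set $\{\Psi<e^{-B\l}\}$ therefore occupies at most a quarter
of $\T$. The same lemma, applied to $\Psi-e^{-B\l}$, shows that this
set consists of at most $C_2\l$ arcs. An arc of length $\ell$ contains
at most $N\ell/2\pi+1$ of the points $t_j$.
\end{proof}

Let $A>B$ and $\eta=e^{-A\l}$. Consider the sets
\[
  E_j=\bigl\{y\in[-r/2,r/2]:\ |u(t_j,y)|\le2\eta,\
  |u_y(t_j,y)|\ge\tfrac12e^{-B\l/2}\bigr\}.
\]
They depend on $\f$ but not on $f$. If $E_j$ is nonempty, then by
\eqref{upper} and Lemma~\ref{lem:jensen} the segment splits into at
most $C\l$ intervals on which $u(t_j,\cdot)$ is monotone. Each
interval contributes at most $8\eta e^{B\l/2}$ to the measure of
$E_j$. Hence, for large $\l$,
\begin{equation}\label{Ej}
  |E_j|\le e^{-(A-B)\l}.
\end{equation}
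Suppose that $N\ge4C_2\l$ and $|\f|\le2\eta$ on $\G_f$. Then, for
large $\l$, Lemma~\ref{lem:cauchy} shows that $f(t_j)\in E_j$ for at
least $N/2$ indices $j$.

\subsection{Counting eigenfunctions: end of the proof of
Theorem~\ref{thm:measure}}
Let $N=2m+1\ge4C_2\l$, and condition on the variables $\xi_k$ with
$|k|>m$. The vector $(f(t_1),\dots,f(t_N))$ is then an affine function
of the remaining $N$ variables. The matrix
$N^{-1/2}(\mathbf e_k(t_j))$, $|k|\le m$, is orthogonal. So the
determinant of this affine map has absolute value
\[
  N^{N/2}\delta^Ne^{-\rho m(m+1)}\ge\delta^Ne^{-\rho N^2/4},
\]
and the density of the vector is at most
$2^{-N}\delta^{-N}e^{\rho N^2/4}$.

If $|\f|\le2\eta$ on $\G_f$, the vector lies in one of at most $2^N$
product sets, according to the set of indices with $f(t_j)\in E_j$. By
\eqref{Ej} and $r\le1$, each of these sets has volume at most
$e^{-(A-B)\l N/2}$. Thus, for a fixed $\f$,
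\begin{equation}\label{prob}
  \mathbb P\bigl(\max\nolimits_{\G_f}|\f|\le2\eta\bigr)
  \le\delta^{-N}\exp\bigl(\tfrac14\rho N^2-\tfrac12(A-B)\l N\bigr).
\end{equation}

By the Weyl law with the sharp remainder \cite{Ho2}, the real
eigenspace of frequency $\l$ has dimension at most $C_0\l$. Its unit
sphere for the norm $\|\cdot\|$ has an $\eta$-net with at most
$(3/\eta)^{C_0\l}\le e^{2AC_0\l^2}$ elements. If some normalized
eigenfunction is at most $\eta$ on $\G_f$, then some element of the
net is at most $2\eta$ there.

Put $Q=\max(4C_2,8C_0,2)$, and choose $N$ odd with
$Q\l\le N\le2Q\l$. Summing \eqref{prob} over the net, we bound the
probability in the theorem by
\[
  \exp\Bigl(-\bigl(\tfrac14AQ-\tfrac12BQ-\rho Q^2\bigr)\l^2
  +2Q\l\,|\log\delta|\Bigr).
\]
The constants $B$ and $Q$ do not depend on $A$. Choose $A$ so large
that the coefficient in parentheses is at least $2$. The bound is then
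at most $e^{-\l^2}$ for large $\l$.

There are $O(\Lambda^2)$ frequencies below $\Lambda$, so these
probabilities are summable. By the Borel--Cantelli lemma,
\eqref{good} holds almost surely for all real eigenfunctions of large
frequency. Taking real and imaginary parts extends it to complex
ones.\qed

\section{Remarks. Open questions}

\subsection{Sharpness}
Some control hypothesis is necessary for \eqref{observe}. On $S^2$
take $\f=(z_1+iz_2)^m$. On a shell $a\le\tau\le b$ we have
$|\f|e^{-m\tau}\le1$, with equality only along one half of the
complexified equator. If a compact subset of the shell misses this
half, then \eqref{observe} fails for it by an exponential factor.

\subsection{Parallels}
Theorem~\ref{thm:category} may be compared with the one-parameter
family of parallels. The zeros of the Legendre polynomials $P_m$ are
dense in $[-1,1]$, so each of the open sets
\[
  \bigcup_{m\ge k}\{x:|P_m(x)|<e^{-m^2}\}
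\]
is dense. By Baire's theorem, a generic parallel is \emph{not} good.
The meridians meet a complexified parallel only at real points, so
Theorem~\ref{thm:control} does not apply. By Remark~\ref{rem:sextic},
arbitrarily small sextic perturbations restore control.

\subsection{What is not proved}
The control condition is only sufficient. If an algebraic curve on
$S^2$ has all its intersections with some great circle real, the
argument gives no information about harmonics concentrating on that
circle. In particular, the question of Bourgain and Rudnick is not
answered here for every curve.

A wave that crosses a nodal curve at a real point should be
accompanied by its mirror image. One therefore expects a curve that is
not good to admit a family of uncontrolled geodesics invariant under
reflection at all the intersection points. Conics, whose billiards are
integrable, are the natural source of such families. This suggests the
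following statement.

\begin{Conj}
A connected analytic arc on the round two-sphere that is not good lies
on a great circle or on a quadratic cone with vertex at the center.
\end{Conj}

\begin{thebibliography}{99}

\bibitem{BB} V.~M. Babich and V.~S. Buldyrev, \emph{Short-wavelength
diffraction theory: asymptotic methods}, Springer, 1991.

\bibitem{BLR} C.~Bardos, G.~Lebeau and J.~Rauch, \emph{Sharp
sufficient conditions for the observation, control, and stabilization
of waves from the boundary}, SIAM J. Control Optim. \textbf{30}
(1992), 1024--1065.

\bibitem{BR11} J.~Bourgain and Z.~Rudnick, \emph{On the nodal sets of
toral eigenfunctions}, Invent. Math. \textbf{185} (2011), 199--237.

\bibitem{BR12} J.~Bourgain and Z.~Rudnick, \emph{Restriction of toral
eigenfunctions to hypersurfaces and nodal sets}, Geom. Funct. Anal.
\textbf{22} (2012), 878--937.

\bibitem{CR} R.~Chang and A.~Rabinowitz, \emph{Scaling asymptotics for
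Szeg\H{o} kernels on Grauert tubes}, J. Geom. Anal. \textbf{33}
(2023).

\bibitem{DF} H.~Donnelly and C.~Fefferman, \emph{Nodal sets of
eigenfunctions on Riemannian manifolds}, Invent. Math. \textbf{93}
(1988), 161--183.

\bibitem{ET} L.~El-Hajj and J.~A. Toth, \emph{Intersection bounds for
nodal sets of planar Neumann eigenfunctions with interior analytic
curves}, J. Differential Geom. \textbf{100} (2015), 1--53.

\bibitem{Gr} H.~Grauert, \emph{On Levi's problem and the imbedding of
real-analytic manifolds}, Ann. of Math. \textbf{68} (1958), 460--472.

\bibitem{GS} V.~Guillemin and M.~Stenzel, \emph{Grauert tubes and the
homogeneous Monge--Amp\`ere equation}, J. Differential Geom.
\textbf{34} (1991), 561--570.

\bibitem{Hay} W.~K. Hayman, \emph{The local growth of power series: a
survey of the Wiman--Valiron method}, Canad. Math. Bull. \textbf{17}
(1974), 317--358.

\bibitem{Ho1} L.~H\"ormander, \emph{The analysis of linear partial
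differential operators I}, Springer, 1983.

\bibitem{Ho2} L.~H\"ormander, \emph{The spectral function of an
elliptic operator}, Acta Math. \textbf{121} (1968), 193--218.

\bibitem{Jung} J.~Jung, \emph{Sharp bounds for the intersection of
nodal lines with certain curves}, J. Eur. Math. Soc. \textbf{16}
(2014), 273--288.

\bibitem{LS} L.~Lempert and R.~Sz\H{o}ke, \emph{Global solutions of
the homogeneous complex Monge--Amp\`ere equation and complex
structures on the tangent bundle of Riemannian manifolds}, Math. Ann.
\textbf{290} (1991), 689--712.

\bibitem{MW} D.~Mangoubi and A.~Weller Weiser, \emph{Harmonic
functions vanishing on a cone}, Israel J. Math. \textbf{230} (2019).

\bibitem{TX} J.~A. Toth and X.~Xiao, \emph{$L^2$ restriction bounds
for analytic continuations of quantum ergodic Laplace eigenfunctions},
preprint, 2025.

\bibitem{TZ09} J.~A. Toth and S.~Zelditch, \emph{Counting nodal lines
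which touch the boundary of an analytic domain}, J. Differential Geom.
\textbf{81} (2009), 649--686.

\bibitem{TZ21} J.~A. Toth and S.~Zelditch, \emph{Nodal intersections
and geometric control}, J. Differential Geom. \textbf{117} (2021),
345--393.

\end{thebibliography}

\end{document}
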